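# Posets with planar cover graphs have bounded Boolean dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1989 Nešetřil and Pudlák asked whether planar posets have bounded Boolean dimension. We prove that they do. More generally, Boolean dimension is bounded for posets whose cover graphs embed in any fixed surface. It follows that planar digraphs, and digraphs of bounded genus, have reachability labels of O(log n) bits. This is optimal up to a constant factor and improves Thorup's O(log² n) bound from 2004.

## 1. Introduction

The *Boolean dimension* bdim(P) of a finite poset P is the least d for which there are d linear orders on P with the following property: for distinct x and y, whether x < y in P is a fixed Boolean function of the d bits "x precedes y in the i-th order". The orders need not be linear extensions.

Nešetřil and Pudlák [11] proved that n-element posets have Boolean dimension O(log n). They asked whether it is bounded for posets with planar diagrams. The question is now usually posed for the larger class of posets with planar cover graphs. The analogous statements are false for Dushnik–Miller dimension [9] and for local dimension [3]. The main partial results are these.

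- Mészáros, Micek and Trotter [10] bounded the Boolean dimension of a poset in terms of that of its components, and of its blocks.
- Felsner, Mészáros and Micek [6] proved boundedness for cover graphs of bounded treewidth. Joret, Micek, Pilipczuk and Walczak [8] proved it for posets of bounded cliquewidth.
- Blake, Micek and Trotter [2] proved boundedness for posets with a planar cover graph and a unique minimal element.
- Blake, Hodor, Micek, Seweryn and Trotter [1] bounded the dimension, and hence the Boolean dimension, of posets with planar cover graphs and no large standard example.

We answer the question in full, and on every surface.

**Theorem 1.** *For every g ≥ 0 there is a constant d(g) such that every poset whose cover graph has Euler genus at most g has Boolean dimension at most d(g). In particular, posets with planar cover graphs have bounded Boolean dimension.*

A *reachability labeling scheme* gives each vertex of a digraph a bit string, so that whether u reaches v can be decided from their two strings alone. The best known bound for n-vertex planar digraphs was Thorup's O(log² n) bits [14]. Holm, Rotenberg and Thorup [7] gave a linear-space, constant-time oracle, but it is not a labeling scheme. Whether O(log n) bits suffice is asked in [2] and [6].

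**Corollary 2.** *For fixed g, the n-vertex digraphs of Euler genus at most g admit a reachability labeling scheme with O(log n)-bit labels.*

This order of magnitude is optimal, since the vertices of a directed path need distinct labels.

**Outline.** A standard layering, together with the theorem of [2], reduces the planar case to one task. Given a vertex s, we must decide whether a reaches b, where b is reachable from s and a is not. Section 5 converts this task into a question about a set of points and a nested family of intervals on a line. Section 4 describes the sets that occur. Section 3 answers the resulting questions with boundedly many comparisons. Sections 6 and 7 assemble the proof. The constants are large, and we do not optimize them.

## 2. Preliminaries

A *DAG* is a finite acyclic digraph, without parallel edges. We write x ⪯ y if there is a directed path from x to y, possibly of length zero. The cover graph of this order is a subgraph of the DAG. Conversely, every poset is the reachability order of its oriented cover graph. So it suffices to study DAGs.

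The definition of Boolean dimension applies to any relation on ordered pairs of distinct elements of a finite set. We also need a two-sided version.

Let A and B be finite sets. A *comparison* is a statement f(a) < f′(b), where f: A → ℝ and f′: B → ℝ are arbitrary functions. The *cost* of a relation on A × B is the least number of comparisons of which it is a Boolean function.

Both Boolean dimension and cost are subadditive under Boolean combinations. Each of the following takes one comparison:

- a reversed or non-strict inequality, with infinite values allowed;
- a statement about a alone, or about b alone;
- the statement that an object determined by a precedes an object determined by b in a fixed linear order.

A decision procedure that makes O(1) comparisons adaptively also has cost O(1). In Sections 3–6, O(1) denotes an absolute constant.

We use three facts.

**Fact A** ([2, Theorem 1]). *A poset with a planar cover graph and a unique minimal element has Boolean dimension at most 10.* The original version of [2] gives 13. Any constant suffices here.

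**Fact B** ([10, Theorem 2.1]). *If every component of a poset has Boolean dimension at most d, then the poset has Boolean dimension at most 2 + d + 4·2^d.*

**Fact C.** *Let a set be partitioned into k classes. Suppose a relation has Boolean dimension at most d on each class, and cost at most d on each product of two different classes. Then it has Boolean dimension at most k²d + 4⌈log₂ k⌉.*

*Proof.* By [10, Lemma 3.2], 4⌈log₂ k⌉ linear orders determine the classes of both elements of a pair. A comparison between two disjoint sets is realized by one linear order: sort their union by the values of f and f′, putting the second set first in ties. Extend all the orders arbitrarily to the whole set. ∎

## 3. Triples on a line

A family of intervals is *laminar* if any two of its members are disjoint or nested. A *triple system* is a finite family of pairwise disjoint three-element subsets of ℝ. The elements of the triples are called *special points*.

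Two disjoint intervals are *linked* if some triple meets both. The system is *sparse* if, among any n pairwise disjoint intervals, at most 8n pairs are linked.

In this section x, y and z range over a finite set of non-special reals, the *query points*.

**Lemma 3.** *Suppose the points of each triple are named c, p, q. Suppose the intervals with ends c, p form a laminar family, and p is always on the same side of c. Suppose the same two conditions hold for q. Then the system is sparse.*

*Proof.* By enlarging the n intervals, we may assume that they partition ℝ. Call them parts. The pairs of distinct parts joined by some pair {c,p} form an outerplanar graph, so there are at most 2n of them. The same holds for {c,q}.

Any other linked pair is joined by {p,q} for a triple that meets three parts. Fix a part X and consider the triples with c ∈ X and p, q ∉ X. By laminarity, both p and q decrease as c increases. Suppose their points p occupy d_p(X) parts and their points q occupy d_q(X) parts. By monotonicity, the pairs {p,q} join at most d_p(X) + d_q(X) pairs of parts. The sum of these numbers over X is at most 4n. ∎

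A triple system is *bundled* if it is partitioned into *bundles* β, each with an open interval X_β and a *pillar* π_β, so that the following hold.

- **(B1)** The pillar π_β and the ends of X_β are neither special points nor query points. Every triple u < v < w of β lies in X_β and has u < π_β < w.
- **(B2)** The intervals X_β are distinct and form a laminar family. If X_γ ⊊ X_β, then X_γ contains neither π_β nor any special point of β.
- **(B3)** Either every triple of the system has its middle point left of its pillar, or every triple has it right of its pillar.

The next proof adapts the pillar recursion that Davies and McCarty [4] used to colour circle graphs.

**Lemma 4.** *Every sparse system can be partitioned into O(1) bundled systems.*

*Proof.* We build a rooted tree of open intervals, with root ℝ. Each node containing at least two special points is cut into children. All cuts avoid the special points and the query points.

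The *outer intervals* of a node X are the siblings of X and of its ancestors. They are pairwise disjoint. Let N(X) be the set of outer intervals linked to X. We maintain |N(X)| ≤ 52, which holds at the root.

To split X, scan its special points from left to right. As soon as the current piece is linked to at least 24 members of N(X), cut just after the current point and start a new piece. One point contributes at most two links, so every piece is linked to at most 25 members of N(X).

Suppose k cuts are made. Sparsity, applied to N(X) and the first k pieces, gives 24k ≤ 8(k + 52). Hence k ≤ 26. If all special points of X lie in one piece, make one more cut between two of them, so that the construction terminates. There are at most 28 children, and each child X′ has |N(X′)| ≤ 25 + 27 = 52.

The parent of a member of N(X) is a proper ancestor of X. We can therefore colour the nodes from the root down with 53 colours, so that each X is coloured differently from the parents of all members of N(X).

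The *home* of a triple u < v < w is the smallest node containing it. Classify the triples by three data:

1. the colour of the home;
2. the index, from the left, of the child of the home that contains u;
3. whether v lies in that same child.

There are O(1) classes. Within a class, the triples with a common home X form a bundle β. Put X_β = X, and let π_β be the right end of the specified child. Then (B1) and (B3) hold.

Suppose X_γ ⊊ X_β for two bundles of one class. Then X_γ lies in a child of X_β, so it misses π_β. If a triple of β met X_γ, it would also meet a child of X_β disjoint from X_γ. That child would belong to N(X_γ), so X_γ and X_β would have different colours. This proves (B2). ∎

If no bundle has interval ℝ, we add an empty bundle with interval ℝ and pillar +∞. For x < y, let β(x,y) be the bundle whose interval is the smallest one containing both x and y.

**Lemma 5.** *In a bundled system, the following hold for query points x < y, where β = β(x,y).*

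*(a) Every triple with u < x < v < y < w belongs to β.*

*(b) For each bundle γ, fix a function φ_γ: X_γ → [−∞,∞] that depends only on the position of its argument relative to π_γ and the special points of γ. Then one comparison decides whether φ_β(x) > φ_β(y). The same holds with < in place of >.*

*(c) For each triple, choose an open interval whose ends are two of its points. Then one comparison decides whether the chosen interval of some triple of β contains x but not y.*

*Proof.* (a) Suppose the triple belongs to γ. Then x, y ∈ X_γ, so X_β ⊆ X_γ. Since v ∈ X_β, (B2) forces γ = β.

(b) The *atoms* of a bundle γ are the maximal bundle intervals properly contained in X_γ, together with the remaining single points of X_γ. By (B2), φ_γ is constant on each atom.

Define a linear order on the query points recursively, starting from ℝ. Inside X_γ, arrange the atoms by increasing value of φ_γ, breaking ties from left to right. Then order each atom recursively.

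The points x < y lie in different atoms of β. So y precedes x exactly when φ_β(x) > φ_β(y). For the opposite inequality, negate the functions.

(c) Let α_γ(x) be the least right end of a chosen interval of γ that contains x, or ∞ if there is none. We must decide whether α_β(x) < y.

If α_β(x) < y, then α_β(x) < α_β(y), since α_β(y) > y. If y < α_β(x) < ∞, then the interval defining α_β(x) also contains y, so α_β(y) ≤ α_β(x). The last inequality also holds if α_β(x) = ∞. Thus the condition is equivalent to α_β(x) < α_β(y), and (b) applies. ∎

**Lemma 6.** *For a sparse system, the relation between x and y given by "some triple satisfies u < x < v < y < w" has cost O(1).*

*Proof.* By Lemma 4 we may assume that the system is bundled. After reflecting the line and exchanging the roles of x and y if necessary, every middle point is left of its pillar.

Test that x < y, and put β = β(x,y). By Lemma 5(a), only the triples of β matter. Apply Lemma 5(b) to the indicator functions of the intervals (π_γ,∞) to decide whether x < π_β < y.

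Suppose first that π_β is not between x and y. If a triple of β has u < x < v < y, then x < π_β, and hence y < π_β < w. So it suffices to apply Lemma 5(c) with the intervals (u,v).

Now suppose x < π_β < y. For each bundle γ, define φ_γ as follows.

- For t < π_γ, let φ_γ(t) be the largest w among the triples of γ with u < t < v, or −∞ if there are none.
- For t ≥ π_γ, let φ_γ(t) be the largest point not exceeding t among π_γ and the special points of γ.

The required triple exists exactly when φ_β(x) > y. This is equivalent to φ_β(x) > φ_β(y), which Lemma 5(b) decides. ∎

**Lemma 7.** *Suppose the triples are {p,q,c} with p, q < c. Suppose the intervals [p,c] form a laminar family, and so do the intervals [q,c]. Then the following relation between (x,z) and y has cost O(1):*

*x ≤ y, and some triple satisfies p < x and q < y < c < z.*

*Proof.* Test that x ≤ y, and call a triple as in the statement a *witness*. A witness with q < x exists exactly when

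y < max{c : p < x, q < x, c < z},

where max ∅ = −∞. This is one comparison.

Every other witness satisfies p < x < q < y < c < z. Call such a witness *proper*. To look for one, we may assume x < y < z and discard the triples with q < p. By Lemmas 3 and 4, the remaining triples split into O(1) bundled systems. For each of these it suffices to give a test that accepts whenever there is a proper witness, and accepts only when there is a witness.

Let β = β(x,z). Let Y be the largest bundle interval that contains x and is properly contained in X_β, or ∅ if there is none. Both β and Y are determined by (x,z), and z ∉ Y. Test whether y ∈ Y.

*Case 1: y ∈ Y.* By Lemma 5(a), every triple with p < x < q < y < c lies in Y. It therefore has c < z automatically. Lemma 6 decides whether a proper witness exists.

*Case 2: y ∉ Y.* Now β(x,y) = β, so every proper witness belongs to β. We decide whether β contains a witness.

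The intervals [p,c] of β all contain the pillar, so they are nested. Consider the triples of β with p < x and c < z. If there are none, reject. Otherwise let c₁ and c₂ be their least and greatest values of c. By nestedness, these triples are exactly the triples of β with c₁ ≤ c ≤ c₂. All of these data are determined by (x,z).

If y > c₂, reject. If y < c₁, compare y with the least q among these triples.

Finally, suppose c₁ < y < c₂. Use an additional query point z′, determined by (x,z), slightly greater than c₂. By (B1) and (B2), we can take it so close to c₂ that (c₂,z′] contains no special point, and z′ lies in X_β but in no smaller bundle interval. Then β(y,z′) = β. The bundle β contains a witness exactly when one of its intervals (q,c) contains y but not z′. Lemma 5(c) decides this. ∎

## 4. Interval systems and the one-gap property

Write [m] = {1,…,m}. An *interval system* on [m] assigns to each t an interval I_t of [m] such that t ∈ I_t, and t′ ∈ I_t implies I_{t′} ⊆ I_t.

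**Proposition 8.** *Let I and J be interval systems on [m]. Consider pairs (K,x), where K is an interval of [m] and x ∈ K. The following relation between (K,x) and y ∈ [m] has cost O(1):*

*there is t ∈ K with x ∈ I_t and y ∈ J_t.*

*Proof.* After one comparison, we may assume by symmetry that x ≤ y. Let z = max K. Call t a *candidate* if t ∈ K and x ∈ I_t. Call it a *witness* if also y ∈ J_t. The candidates are determined by (K,x).

For t ≤ y, we have y ∈ J_t exactly when y ≤ max J_t. So if y ≥ z, we just compare y with the greatest value of max J_t over all candidates. If y < z, the same test over the candidates t < x finds any witness t < x.

It remains to treat x ≤ y < z and witnesses with x ≤ t ≤ z. Put ε = 1/(100m) and define

- c_t = t + 1/2,
- p_t = min I_t − 1/4 − εt,
- q_t = min J_t − 1/3 − εt,
- r_t = max J_t + 2/3 − εt.

The triples {p_t,c_t,r_t} are pairwise disjoint and contain no integer. The same is true of the triples {p_t,q_t,c_t}.

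The intervals [p_t,c_t] are laminar. Indeed, let t < t′. If t ∉ I_{t′}, then c_t < p_{t′}. Otherwise I_t ⊆ I_{t′}, so p_{t′} < p_t. The same argument applies to the intervals [q_t,c_t]. The intervals [c_t,r_t] are laminar too: if t′ ∉ J_t then r_t < c_{t′}, and otherwise r_{t′} < r_t.

Now t is a witness with x ≤ t < y exactly when

p_t < x < c_t < y < r_t.

Lemmas 3 and 6 handle these witnesses. Similarly, t is a witness with y ≤ t ≤ z exactly when

p_t < x and q_t < y < c_t < z + 1.

Lemma 7 handles these. ∎

For nonempty S ⊆ [m], let hull(S) be the smallest interval containing S. A *gap* of S is the set of integers strictly between two consecutive elements of S. A family 𝒮 of nonempty subsets of [m] has the *one-gap property* if, for all S, S′ ∈ 𝒮,

whenever S′ meets a gap G of S, we have S′ ∖ S ⊆ G.

**Lemma 9.** *If 𝒮 has the one-gap property, there are interval systems I⁻ and I⁺ with the following property. Every S ∈ 𝒮 can be written as S⁻ ∪ S⁺, where for each sign σ there is x ∈ S^σ with*

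S^σ = {t ∈ hull(S^σ) : x ∈ I^σ_t}.

*Proof.* Order sets lexicographically: of two distinct sets, the earlier one contains the least element of their symmetric difference. A *predecessor* of S is a lexicographically earlier member of 𝒮 with the same hull. A *successor* is a later one with the same hull.

*Step 1. A gap of S met by a successor is never strictly left of a gap of S met by a predecessor.*

Suppose a successor S″ meets the gap G″, a predecessor S′ meets the gap G′, and G″ is strictly left of G′. Choose v ∈ S″ ∩ G″ and w ∈ S′ ∩ G′. Since S″ ∖ S ⊆ G″, we have w ∉ S″.

Let u = min(S △ S″). Then u ∈ S ∖ S″ and u < v. The least element of S △ S′ belongs to S′ ∖ S ⊆ G′. So S and S′ agree to the left of G′, which gives u ∈ S′.

Thus u < v < w, with u, w ∈ S′ ∖ S″ and v ∈ S″. Since the hulls are equal, S′ meets two gaps of S″. This contradicts the one-gap property.

*Step 2. Splitting the sets.*

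Cut S at its first gap met by a successor. Let S⁻ be the left part and S⁺ the right part. If there is no such gap, put S⁻ = S and S⁺ = {max S}. Every gap of S⁻ or S⁺ is a gap of S. No successor meets a gap of S⁻, and by Step 1 no predecessor meets a gap of S⁺.

Fix a sign σ. List 𝒮 by decreasing size of hull. Break ties lexicographically if σ = +, and in the reverse order if σ = −. A member of 𝒮 that meets a gap of S has its hull contained in hull(S). Consequently:

(∗) If S′ ∈ 𝒮 meets a gap of S^σ, then S′ is listed after S.

*Step 3. The interval system.*

Let 𝒢 consist of all gaps of all the sets S^σ. Let I^σ_t be the intersection of the members of 𝒢 that contain t, or [m] if there are none. This is an interval system.

Fix S ∈ 𝒮. We claim that some x ∈ S^σ lies in every member of 𝒢 that meets S^σ. If no member meets S^σ, any x will do. Otherwise, take the last-listed set S₂ for which some gap G₂ of S₂^σ meets S^σ, and choose x ∈ G₂ ∩ S^σ.

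Let G₁ be any gap of any S₁^σ that meets S^σ. If x ∈ S₁, then (∗) would place S₁ after S₂, contrary to the choice of S₂. Hence x ∈ S ∖ S₁ ⊆ G₁, which proves the claim.

By the claim, x ∈ I^σ_t for every t ∈ S^σ. If instead t ∈ hull(S^σ) ∖ S^σ, then t lies in a gap of S^σ. That gap belongs to 𝒢 and does not contain x, so x ∉ I^σ_t. ∎

Applying Proposition 8 once for each sign gives the result we need.

**Corollary 10.** *Let 𝒮 have the one-gap property and let J be an interval system. The relation between S ∈ 𝒮 and y ∈ [m] given by "y ∈ J_t for some t ∈ S" has cost O(1).*

## 5. Reaching a principal up-set in the plane

**Proposition 11.** *Let D be a planar DAG and s a vertex. Let B be the set of vertices reachable from s, and let A be its complement. The relation a ⪯ b on A × B has cost O(1).*

No edge goes from B to A. Call the edges from A to B *entry edges*. For a ∈ A, let E(a) be the set of entry edges whose tails are reachable from a. Directed paths from a to these tails stay in A.

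Draw D with s on the outer face. Attach to s an auxiliary ray coming from infinity, and regard it as the edge by which every path starting at s enters s.

We use leftmost and rightmost paths, as in [2]. Two distinct directed paths from s to b first diverge at some vertex. The one whose next edge comes first clockwise after their common incoming edge is *left* of the other. This is a linear order on the directed paths from s to b. Let L(b) be the leftmost path and R(b) the rightmost.

If u lies on L(b), then L(u) is an initial segment of L(b). Otherwise, substituting L(u) would give a path further left. Hence the paths L(b) form a spanning tree L of D[B], directed away from s. Likewise the paths R(b) form a tree R.

Let T ∈ {L,R}. Each edge of D[B] outside T determines a fundamental cycle C of T. Write top(C) for the head of that edge. The cycle consists of two directed paths ending at top(C), so every vertex of C reaches top(C). A cycle *encloses* a point if the point lies in its open interior.

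**Lemma 12.** *Let e be an entry edge with head x. Suppose x ⪯ b, but x lies on neither L(b) nor R(b). Then some fundamental cycle C of L or R encloses the tail of e and satisfies x ⪯ top(C) ⪯ b.*

*Proof.* Note that x ≠ s, b. Take a directed path W from s to b through x. Let f = wx be its edge entering x, and f′ its edge leaving x. By symmetry, assume that e meets W from the left, so that f, e, f′ occur in this clockwise order at x.

Let z be the first vertex of W after x that lies on L(b). Let W′ consist of L(w), then f, then the part of W from x to z. Let u be the last vertex of L(w) that lies on L(z).

Both W′ and L(z) begin with L(u). Their parts from u to z are internally disjoint, so they form a cycle Z. The vertex x is internal to the W′ part.

The path L(u) and the auxiliary ray meet Z only at u. So the edge by which they enter u lies outside Z. Since L(z) is left of W′, the interior of Z lies to the left of W′ as W′ leaves u. It stays on the left along the whole W′ part of Z. Hence e arrives at x from the interior. The tail of e is not in B, so Z encloses it.

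The cycle Z is the sum modulo 2 of the fundamental cycles of its edges outside L. Its interior is the corresponding sum of their interiors. So one of these fundamental cycles C encloses the tail of e.

Every edge of Z outside L is either f or an edge of W between x and z. Therefore x ⪯ top(C) ⪯ z ⪯ b. ∎

*Proof of Proposition 11.* For T ∈ {L,R} and a ∈ A, let 𝒞_T(a) be the set of fundamental cycles C of T that enclose a and satisfy a ⪯ top(C).

The fundamental cycles of T that enclose a have nested interiors. Indeed, the edges outside T form a spanning tree of the dual of D[B]. These cycles correspond to the edges of its path from the face containing a to the outer face.

If 𝒞_T(a) is nonempty, let C₀ be its outermost member. Choose a directed path from a to top(C₀), and let x_T(a) be the head of its entry edge. We claim that

x_T(a) ⪯ top(C) for every C ∈ 𝒞_T(a).  (1)

The vertex x_T(a) is inside or on C, because it is joined to a by a path whose other vertices are all in A. The vertex top(C₀) is outside or on C. So a directed path from x_T(a) to top(C₀) meets C, which proves (1).

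Next we claim that a ⪯ b if and only if, for some T ∈ {L,R}, one of the following holds:

- (i) x_T(a) is defined and x_T(a) ⪯ b;
- (ii) the head of some edge of E(a) lies on T(b).

Either condition implies a ⪯ b. Conversely, let e be the entry edge of a directed path from a to b, and suppose (ii) fails for both trees. Lemma 12 gives a fundamental cycle C, of some tree T ∈ {L,R}, that encloses the tail of e and satisfies a ⪯ top(C) ⪯ b. The path from a to the tail of e avoids C, so C encloses a. Hence C ∈ 𝒞_T(a), and (1) gives (i).

The reachability order on B has a planar cover graph and the unique minimal element s. By Fact A and an equality test, (i) has cost O(1).

It remains to treat (ii) for a fixed T. Delete the edges of D[B] outside T. Take a thin neighbourhood of the union of T and the auxiliary ray. Its boundary is a topological line Λ. This line bounds a half-plane containing D[A], and each entry edge crosses Λ exactly once, near its head.

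Mark these crossing points. Also mark one further point y_b of Λ next to each vertex b ∈ B. Number all marked points 1,…,m along Λ. For a marked point t, let v(t) be the vertex of B next to which it lies, and put

J_t = {t′ : v(t′) is v(t) or a descendant of v(t) in T}.

The line Λ follows a depth-first tour of T, so J is an interval system. Let S_a ⊆ [m] be the set of crossing points of the edges in E(a). Condition (ii) says exactly that y_b ∈ J_t for some t ∈ S_a. By Corollary 10, it suffices to show that the nonempty sets S_a have the one-gap property.

Suppose t ∈ S_{a′} lies between consecutive elements u < v of S_a, and t′ ∈ S_{a′} ∖ S_a lies outside this gap. Directed paths from a to u and to v together contain a curve from u to v in the half-plane. Similarly, directed paths from a′ contain a curve from t to t′.

The four ends are distinct and alternate on Λ, so the two curves meet. Since the drawing has no crossings, they share a vertex of A. That vertex is reachable from a and leads to t or t′. Thus t or t′ belongs to S_a, a contradiction. ∎

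## 6. The planar case of Theorem 1

We use the layering of Thorup [14], known for posets as unfolding [13]. Until the last paragraph of this section, the argument applies on every surface.

Let D be a DAG. By Fact B we may assume that its underlying graph is connected. Fix a vertex v₀, and let W₀ be the set of vertices reachable from v₀. For odd i, let W_i be the set of vertices that reach W_{i−1}. For even i ≥ 2, let W_i be the set of vertices reachable from W_{i−1}. Put V₀ = W₀ and V_i = W_i ∖ W_{i−1}.

Each W_i induces a connected graph, and all its neighbours lie in W_{i+1}. The layers V_i partition the vertex set. The set W_i is closed upwards for even i and closed downwards for odd i. It follows that even layers are closed upwards and odd layers are closed downwards.

Hence an edge between different layers goes from an odd layer to an adjacent even layer. So every directed path lies in some D_i = D[V_i ∪ V_{i+1}], and a directed path between two vertices of one layer stays in that layer.

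The graphs D_i with i even are vertex-disjoint, as are those with i odd. Reachability in D is the union of the reachability relations of these two disjoint unions, with any missing vertices added as isolated vertices. By Fact B, it suffices to bound the Boolean dimension of each D_i.

Put H₀ = D₀, with s = v₀. For i ≥ 1, obtain H_i from D[W_{i+1}] by contracting W_{i−1} to a vertex s, discarding loops and duplicate edges, and reversing all edges if i is odd. Then:

- H_i is a DAG whose underlying graph is a minor of that of D, and no edge enters s;
- the vertices reachable from s are exactly those of {s} ∪ V_i, and every other vertex reaches this set;
- reachability in D_i is a restriction of reachability in H_i, or of its reverse.

Now suppose D is planar, so that every H_i is planar. Apply Fact A to {s} ∪ V_i in H_i. It shows that reachability within each layer has Boolean dimension at most 10. By Proposition 11, reachability between V_i and V_{i+1} has cost O(1) in one direction, and it is empty in the other. Fact C now bounds the Boolean dimension of D_i. This proves Theorem 1 for g = 0. ∎

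## 7. Surfaces and labels

To pass to other surfaces, we handle reachability through one directed path. Here O_g(1) denotes a constant depending only on g.

**Lemma 13.** *Let H be a DAG embedded in a surface of Euler genus g, and let Q be a directed path in H. There is a relation ℛ of Boolean dimension O_g(1) that is contained in reachability and contains every pair (x,y) of distinct vertices with x ⪯ q ⪯ y for some q ∈ Q.*

*Proof.* Number the vertices of Q in order. Let ℓ(x) be the last vertex of Q that reaches x, or −∞ if there is none. Let h(x) be the first vertex of Q reachable from x, or +∞ if there is none. Both functions are nondecreasing along directed paths.

The required pairs are those with h(x) ≤ ℓ(y), which is one comparison. We partition the vertices into O_g(1) classes and use this relation between different classes. By Fact C, it remains to define ℛ within each class.

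One class is Q, on which we use its order. The vertices with ℓ = −∞ form a second class, and the remaining vertices with h = +∞ form a third. On these two classes we use the empty relation.

Every other vertex x has finite values ℓ(x) < h(x). Choose a directed path P_x from ℓ(x) through x to h(x). Its internal vertices avoid Q. The function ℓ is constant on its *initial part*, up to x. The function h is constant on its *final part*, from x on.

Thicken Q to a thin disc Δ. Choose a boundary point near each end of Q, off all edges, to divide ∂Δ into two sides. Close the part of P_x outside Δ with a chord of Δ, obtaining a closed curve Γ_x. Classify x by the side on which P_x leaves Δ, the side on which it returns, and the homology class η of Γ_x modulo 2. This gives at most 4·2^g classes. Fix one of them.

Call a pair (x,y) in this class

- *crossing* if ℓ(x) < ℓ(y) < h(x) < h(y);
- *nested* if ℓ(x) < ℓ(y) < h(y) < h(x).

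Suppose P_x and P_y share a vertex, for a pair of either kind. That vertex cannot be in both initial parts or in both final parts. So x and y are comparable, and the monotonicity of ℓ gives x ⪯ y. For a nested pair this contradicts the monotonicity of h.

Suppose instead that P_x and P_y are disjoint. Then Γ_x and Γ_y can meet only in Δ. So the ends of their chords alternate on ∂Δ exactly when the mod 2 intersection number η·η equals 1.

If the paths of the class leave and return on the same side, the ends alternate for crossing pairs and do not alternate for nested pairs. If the paths use opposite sides, the reverse holds. Hence, for one of the two kinds of pairs, the paths are never disjoint. One of the following cases therefore occurs.

*Every crossing pair has x ⪯ y.* Let ℛ consist of the pairs with ℓ(x) < ℓ(y) and h(x) < h(y). These are exactly the required pairs together with the crossing pairs. Each strict inequality is decided by two linear orders that break ties in opposite ways, so four orders suffice.

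*There are no nested pairs.* Let ℛ be the interval order given by h(x) ≤ ℓ(y). If an element were incomparable in ℛ with all elements of a three-element chain, it would form a nested pair with the middle one. So ℛ is a semiorder. By Rabinovitch's theorem [12], every semiorder has dimension at most 3. ∎

*Proof of Theorem 1.* Let D have Euler genus at most g. By Section 6, it suffices to bound the Boolean dimension of each H = H_i. Embed H cellularly in a surface of Euler genus at most g.

Take a tree directed away from s that spans the vertices reachable from s. Add one outgoing edge from each other vertex. Such an edge exists, and by acyclicity the result is a spanning tree T of H. Every path of T starting at s is the union of at most two directed paths.

By the tree–cotree decomposition (see [5]), there are at most g edges outside T such that deleting the paths of T from s to their ends leaves a planar graph H′. The deleted vertices are covered by at most 4g directed paths.

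A directed path of H either lies in H′ or meets one of these paths. So reachability in H is the union of reachability in H′ and at most 4g relations given by Lemma 13. The first relation has bounded Boolean dimension by the planar case, with the deleted vertices regarded as isolated. This completes the proof. ∎

*Proof of Corollary 2.* Contract the strongly connected components. The result is a DAG of Euler genus at most g. By Theorem 1, its reachability order is determined by d = d(g) linear orders and a Boolean function.

Label each vertex with the d ranks of its component and the truth table of that function. This takes d⌈log₂ n⌉ + 2^d bits. Two vertices with equal ranks lie in one component and reach each other. For any other pair, d comparisons and one table lookup decide reachability. ∎

Our proof does not cover arbitrary proper minor-closed classes of cover graphs. Whether Boolean dimension is bounded for all of them, as suggested in [8], remains open.
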